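\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Finite Time Singularity Beyond the Yudovich Class]
{Finite Time Singularity for the 2D Euler Equation\\ Just Beyond the Yudovich Class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Yudovich proved that the 2D Euler equation has unique global solutions when the $L^p$ norms of the vorticity are $O(\Theta(p))$ and $\int^\infty \frac{dp}{p\Theta(p)}=\infty$. We show that this condition is the exact threshold for finite time singularity formation. We first prove local existence in a space of compactly supported vorticities that may diverge logarithmically along a line. These solutions have log-Lipschitz velocities, are unique among admissible weak solutions, and stay regular forever when Yudovich's condition holds. For every $\Theta$ for which it fails, we then construct such a solution whose velocity loses all Osgood moduli of continuity in finite time. Vorticity of size $(\log\log\frac1{|x_2|})^{1+\eps}$ is enough for this. The results hold on both the plane and the half-plane.
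\end{abstract}

\maketitle

\section{Introduction and Main Results}\label{S1}

The vorticity of an ideal incompressible fluid in two dimensions solves the Euler equation
\begin{equation}\label{1.1}
\partial_t\om+u\cdot\nabla\om=0,
\end{equation}
where the velocity is
\begin{equation}\label{1.2}
u(t,x):=\frac1{2\pi}\int_{\R^2}\frac{(x-y)^\perp}{|x-y|^2}\,\om(t,y)\,dy .
\end{equation}
We take $y^\perp:=(y_2,-y_1)$, so that $\om=\partial_2u_1-\partial_1u_2$. Our vorticities will be odd in $x_2$, and we identify them with their restrictions to $H:=\R\times\R^+$. Then $u_2=0$ on $\partial H$, so they are solutions on the plane and on the half-plane at the same time.

Smooth solutions are global by the results of H\"older \cite{Hol} and Wolibner \cite{Wol}, and Yudovich \cite{Yud1} proved global existence and uniqueness for bounded vorticities. He later extended this to some unbounded ones \cite{Yud2} (see also Serfati \cite{Ser}). Given a continuous non-decreasing $\Theta:[1,\infty)\to[1,\infty)$, let $Y_\Theta$ be the space of all $\om$ with $\sup_{p\ge1}\|\om\|_{L^p}/\Theta(p)<\infty$. Then $Y_\Theta$ is a class of global existence and uniqueness whenever
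\begin{equation}\label{1.3}
\int_1^\infty\frac{dp}{p\,\Theta(p)}=\infty .
\end{equation}
This allows singularities of $\log\log$ type, whose structure was shown to propagate by Drivas, Elgindi, and La \cite{DEL}, but not those of $(\log\log)^{1+\eps}$ type. Related classes were found by Vishik \cite{Vis1} and by Bernicot and Keraani \cite{BK}.

Well-posedness can fail for more singular vorticities. Vishik \cite{Vis2} proved non-uniqueness for the forced equation with $L^p$ vorticity. Hou, Qin, Song, and Zhang recently did so without forcing \cite{HQSZ1} (see that paper for independent work of Choi and others), and also found a sharp uniqueness criterion within a class of stationary vortex arrays \cite{HQSZ2}. Shikh Khalil \cite{Shi} proved strong ill-posedness for vorticity in BMO.

A different question is whether a solution that is unique and regular for some time can break down later. On domains with cusps this was shown by Kiselev and Zlato\v s \cite{KZ}. On the plane, the closest result to ours is by Elgindi, Murray, and Said \cite{EMS}. They proved local well-posedness in an analytic-type space of vorticities with at least three-fold symmetry, and finite time blow-up for the datum equal to $-(r+\vartheta)^{-\alpha}$ in polar coordinates on a fundamental sector, with $\alpha\in(0,1)$. This datum has infinite energy and is not in $L^p_{\rm loc}$ for large $p$. The whole range between \eqref{1.3} and power singularities was thus left open. We close this gap by showing that blow-up occurs as soon as \eqref{1.3} fails.

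To do this we need a local theory that reaches past \eqref{1.3}. Let $X$ be the space of locally Lipschitz $\om:H\to\R$ with bounded support and
\[
\|\om\|_X:=\|\om\|_{L^1}+\big\|\min\{x_2,1\}^{1/2}\,\partial_1\om\big\|_{L^\infty}+\big\|\min\{x_2,1\}\,\partial_2\om\big\|_{L^\infty}<\infty .
\]
Its elements may grow like $\log\frac1{x_2}$ at $\partial H$. A {\it regular solution} on $[0,T)$ is a locally Lipschitz function on $[0,T)\times H$ that satisfies \eqref{1.1} almost everywhere, and whose $X$ norm and support are bounded uniformly on compact subintervals of $[0,T)$. An {\it admissible weak solution} is a divergence-free $v\in C_w([0,T);L^2(\R^2))\cap L^\infty_{\rm loc}([0,T);L^4(\R^2))$ that solves the velocity form of the Euler equation in distributions and satisfies $\|v(t)\|_{L^2}\le\|v(0)\|_{L^2}$. No symmetry is required of $v$, and every finite energy solution with vorticity in $L^\infty_tL^2_x$ qualifies.

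Finally, an {\it Osgood modulus} is a continuous function $\mu$ on $(0,1]$ with $\mu(r)\ge r$ and $\int_0^1\frac{dr}{\mu(r)}=\infty$. We write
\[
\osc(u,r):=\sup_{|x-y|\le r}|u(x)-u(y)|\qquad\text{and}\qquad [u]_\mu:=\sup_{r\in(0,1]}\frac{\osc(u,r)}{\mu(r)} .
\]

\begin{theorem}\label{T1}
Let $\om_0\in X$.

(i) There is a regular solution $\om$ with $\om(0)=\om_0$ on a maximal interval $[0,T_{\om_0})$, and $T_{\om_0}\ge c\|\om_0\|_X^{-1}$ for a universal $c>0$. Its velocity $u$ is log-Lipschitz, locally uniformly in time. Any admissible weak solution with initial velocity $u(0)$ equals $u$ for as long as both are defined.

(ii) If $T_{\om_0}<\infty$, then $\|\om(t)\|_X\ge c\,(T_{\om_0}-t)^{-1}$ for $t<T_{\om_0}$, and
\begin{equation}\label{1.4}
\int_0^{T_{\om_0}}[u(t)]_\mu\,dt=\infty\qquad\text{for every Osgood modulus }\mu .
\end{equation}
\end{theorem}

Our main result decides when such blow-up is possible.

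\begin{theorem}\label{T2}
Let $\Theta:[1,\infty)\to[1,\infty)$ be continuous and non-decreasing.

(i) If \eqref{1.3} holds, then $T_{\om_0}=\infty$ for all $\om_0\in X\cap Y_\Theta$.

(ii) If \eqref{1.3} fails, then there is $\om_0\in X\cap Y_\Theta\cap C^\infty(H)$ with $T_{\om_0}<\infty$.
\end{theorem}

{\it Remarks.} 1. The singularity in (ii) does not depend on our choice of norm. By Theorem~\ref{T1}, the velocity is log-Lipschitz before time $T_{\om_0}$, while no admissible weak solution with this datum has an Osgood modulus on $[0,T_{\om_0})$, even in the time-integrated sense.

\smallskip
2. To our knowledge, this is the first finite time breakdown in a class of local existence and uniqueness for \eqref{1.1} on $\R^2$ with finite energy. It also seems to be the first with vorticity in $L^p$ for all $p<\infty$.

\smallskip
The data in (ii) are explicit. Let $m:\R\to[1,\infty)$ be smooth and non-decreasing, with
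\begin{equation}\label{1.5}
\int_1^\infty\frac{ds}{s\,m(s)}<\infty,\qquad m(s)\ge\log s,\qquad s\,m'(s)\le2\sqrt{\log s},
\end{equation}
the last two only being required for all large $s$. For example, one may have $m(s)=(\log s)^{1+\eps}$ for large $s$, with $\eps\in(0,\frac12]$. Given $\delta\in(0,1)$, let $g$ and $\phi$ be smooth functions on $\R$ such that $g$ is odd, and $\chi_{[\delta,1]}\le g\le\chi_{[0,2]}$ and $\chi_{[0,1]}\le\phi\le\chi_{[0,2]}$ on $\R^+$. For $k\in(0,\infty]$ and $x\in H$ let
\begin{equation}\label{1.6}
m_k(s):=m(\min\{s,k\})\qquad\text{and}\qquad \om_{0,k}(x):=g(x_1)\,\phi(x_2)\,m_k\Big(\log\frac1{x_2}\Big).
\end{equation}
All these data lie in $X$. For $k<\infty$ they are bounded, so their solutions are global.

\begin{theorem}\label{T3}
For any $m$ as above and any $T_0>0$, the following hold for all small $\delta>0$.

(i) The solution with datum $\om_{0,\infty}$ blows up no later than at time $T_0$.

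(ii) For each $k\in(\log\frac1\delta,\infty)$ and $t\ge T_0$, the time $t$ flow map of the solution with datum $\om_{0,k}$ sends $[-\delta,\delta]\times\{0\}$ into $[-e^{-k},e^{-k}]\times\{0\}$.
\end{theorem}

So a fixed segment of fluid particles collapses to a point as the truncation is removed. The proof of (i) is by contradiction, and it does not show that this collapse is the first singularity.

The proof of Theorem \ref{T1} exploits the fact that $\partial_1u_2$ vanishes at $\partial H$ at a power rate, which offsets the growth of $\partial_2\om$. This device, with a weight on the normal derivative only, was used for the generalized SQG equation by Zlato\v s \cite{Zla} (see also Jeong, Kim, and Yao \cite{JKY}). Weighting the tangential derivative as well lets us reach the endpoint $|\partial_2\om|\sim x_2^{-1}$, which is needed to allow unbounded $\om$. A time-dependent length scale in the weights then gives \eqref{1.4}.

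The geometry in Theorem \ref{T3} is the hyperbolic flow of Kiselev and \v Sver\'ak \cite{KS}, and we use a moving trapezoid as Kiselev, Ryzhik, Yao, and Zlato\v s did for generalized SQG patches \cite{KRYZ}. Miao, Tan, Xue, and Xue \cite{MTXX} extended that argument to Biot--Savart laws that barely violate an Osgood condition. In \cite{KRYZ,MTXX,Zla}, a bounded scalar already generates a non-Osgood velocity, so it is enough to control a single level set.

This is not so for \eqref{1.2}. Here the collapse is only fast enough if ever thinner layers of ever larger vorticity keep arriving at the origin along $\partial H$. The general velocity bounds cannot guarantee this, because they allow the layers to be depleted at least as fast as the collapse proceeds. Our key step is to show that $\log(x_1x_2)$ is nearly conserved along all trajectories in the trapezoid, no matter how close to $\partial H$. This keeps $\om$ close to a function of $x_2$ there. Since such a function generates no local vertical velocity, the near conservation sustains itself.

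\bigskip\noindent
{\bf Organization of the Paper.} Section \ref{S2} contains the local theory and the global regularity result. Section \ref{S3} contains the blow-up construction.

\section{Proofs of Theorems \ref{T1} and \ref{T2}(i)}\label{S2}

In this section $C$ and $c$ are positive universal constants whose values may vary. Let $\om\in X$ and $K:=\|\om\|_X$. On $\R\times[1,\infty)$ the function $\om$ is $2K$-Lipschitz and has $L^1$ norm at most $K$, so $|\om|\le CK$ there. Integrating $\partial_2\om$ then gives $|\om(x)|\le CK(1+\log_+\frac1{x_2})$ on $H$. For integers $j\ge2$, integration by parts yields
\[
\int_{\R\times(0,1)}|\om|^j=-\int_H\min\{x_2,1\}\,\partial_2|\om|^j\le jK\int_H|\om|^{j-1}.
\]
Hence $\int_H|\om|^j\le CjK\int_H|\om|^{j-1}$. Induction, interpolation, and \eqref{1.2} now show that
\begin{equation}\label{2.1}
\|\om\|_{L^p}\le Cp\|\om\|_X\quad(p\ge1)\qquad\text{and}\qquad \|u\|_{L^\infty}\le C\|\om\|_{L^1\cap L^4}\le C\|\om\|_X .
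\end{equation}

\begin{lemma}\label{L21}
Let $\om\in X$, $K>0$, $\ell\in(0,1]$, and $\kappa(x):=\min\{x_2/\ell,1\}$. Assume that
\[
|\partial_1\om|\le K\ell^{-1}\kappa^{-1/2}\qquad\text{and}\qquad|\partial_2\om|\le K\ell^{-1}\kappa^{-1}
\]
almost everywhere on $H$, and let $B:=K+\ell^{-1}\osc(u,\ell)$. Then on $H$ we have
\begin{align}
|\partial_1u_1|+|\partial_2u_2|+|u_2|/x_2&\le CB,\label{2.2}\\
|\partial_1u_2|+|\partial_2u_2-u_2/x_2|&\le CB\kappa^{1/2},\label{2.3}\\
|\partial_2u_1|&\le CB(1+|\log\kappa|).\label{2.4}
\end{align}
\end{lemma}

\begin{proof}
Replacing $\om(x)$ and $u(x)$ by $\om(\ell x)$ and $\ell^{-1}u(\ell x)$, we may assume $\ell=1$. Since $\Delta u=(\partial_2\om,-\partial_1\om)$ is locally bounded on $H$, we have $u\in C^1(H)$. If $x_2\ge\frac12$, then $|\Delta u|\le CK$ and $|u-u(x)|\le B$ on $B_{1/4}(x)$. The interior gradient estimate thus gives
\begin{equation}\label{2.5}
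|\nabla u(x)|\le CB\qquad\text{when }x_2\ge\tfrac12 .
\end{equation}

Next fix $x^*\in\partial H$. We have $|u_2|\le3B$ on $B_3(x^*)$ because $u_2=0$ on $\partial H$. A tangential derivative of the odd extension of $\om$ creates no term supported on $\partial H$. So $-\Delta u_2=f$ on all of $B_3(x^*)$, where $f:=\chi_{B_3(x^*)}\partial_1\om$ satisfies $|f(y)|\le2K|y_2|^{-1/2}$. In particular, $\int_{B_r(z)}|f|\le CKr^{3/2}$ for every disk.

Let $V$ be the Newtonian potential of $f$. Summation over dyadic annuli gives $|V|+|\nabla V|\le CK$ on $B_3(x^*)$. For $h=|z-z'|$ it also shows that $|\nabla V(z)-\nabla V(z')|$ is at most
\[
C\int_{B_{3h}(z)}\frac{|f(y)|}{|z-y|}dy+C\int_{B_{3h}(z')}\frac{|f(y)|}{|z'-y|}dy+Ch\int_{\R^2\setminus B_{2h}(z)}\frac{|f(y)|}{|z-y|^2}dy\le CKh^{1/2}.
\]
Since $u_2-V$ is harmonic on $B_3(x^*)$, we obtain $\|\nabla u_2\|_{C^{1/2}(B_2(x^*))}\le CB$. This, \eqref{2.5}, $\nabla\cdot u=0$, and $u_2=\partial_1u_2=0$ on $\partial H$ imply \eqref{2.2} and \eqref{2.3}.

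Finally, \eqref{2.5} gives $|\om(x_1,1)|\le CB$, so $|\om(x)|\le CB+K\log\frac1{x_2}$ for $x_2\le1$. Now \eqref{2.4} follows from $\partial_2u_1=\om+\partial_1u_2$.
\end{proof}

Taking $\ell=1$ and using \eqref{2.1}, we see that any $\om\in X$ satisfies
\begin{equation}\label{2.6}
|\partial_1u|+|\partial_2u_2|+|u_2|/x_2\le C\|\om\|_X\qquad\text{and}\qquad|\partial_2u_1|\le|\om|+C\|\om\|_X .
\end{equation}
In particular, $u$ is log-Lipschitz on $\R^2$.

If $\om$ is a regular solution on $[0,T)$, then $\om\in C([0,T);L^p)$ for all $p<\infty$ by dominated convergence. Hence $u$ is continuous on $[0,T)\times\R^2$, and interior elliptic estimates show that $\nabla u$ is continuous on $[0,T)\times H$. The flow maps $\Phi_t$ of $u$ therefore preserve $\partial H$ and restrict to area-preserving $C^1$ diffeomorphisms of $H$. We have $\om(t)\circ\Phi_t=\om(0)$, so all $L^p$ norms of $\om$ are conserved.

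\begin{lemma}\label{L22}
There is a universal $C_0$ with the following property. Let $\om$ be a regular solution on $[0,T)$ with $\|\om(0)\|_X\le K$ for some $K>0$. Let $\ell:[0,T)\to(0,1]$ be locally absolutely continuous, with $\ell(0)=1$ and
\begin{equation}\label{2.7}
-\ell'(t)\ge C_0\big[K\ell(t)+\osc(u(t),\ell(t))\big]
\end{equation}
for almost all $t$. Then $\|\om(t)\|_X\le6K/\ell(t)$ for all $t\in[0,T)$.
\end{lemma}

\begin{proof}
With $\ell=\ell(t)$ and $\kappa$ as in Lemma \ref{L21}, let
\[
w_1:=\ell^{-1}+(\ell x_2)^{-1/2},\qquad h:=(x_2/\ell)^{1/4}+x_2/\ell,\qquad w_2:=1+h .
\]
Then
\begin{equation}\label{2.8}
\ell^{-1}\kappa^{-1/2}\le w_1\le2\ell^{-1}\kappa^{-1/2}\qquad\text{and}\qquad w_2/x_2\le3\ell^{-1}\kappa^{-1}.
\end{equation}
Let $N(t)$ be the least number such that $|\partial_1\om|\le Nw_1$ and $|x_2\partial_2\om|\le Nw_2$ almost everywhere at time $t$. We have $N(t)\le\|\om(t)\|_X$, so $N$ is locally bounded and $N(0)\le K$. By \eqref{2.8}, the bounds \eqref{2.2}--\eqref{2.4} hold with $B:=N+K+\ell^{-1}\osc(u,\ell)$.

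Consider a trajectory that starts at a point of differentiability of $\om(0)$, and let primes denote time derivatives along it. The functions $f_1:=\partial_1\om$ and $f_2:=x_2\partial_2\om$ satisfy
\[
f_1'=-\partial_1u_1\,f_1-\frac{\partial_1u_2}{x_2}f_2\qquad\text{and}\qquad f_2'=\Big(\frac{u_2}{x_2}-\partial_2u_2\Big)f_2-x_2\,\partial_2u_1\,f_1 .
\]
It follows that
\begin{equation}\label{2.9}
\begin{split}
|f_1'|&\le CBN\big(w_1+\ell^{-1}\kappa^{-1/2}\big)\le CBNw_1,\\
|f_2'|&\le CBN\big(\kappa^{1/2}w_2+x_2\ell^{-1}\kappa^{-1/2}(1+|\log\kappa|)\big)\le CBNh .
\end{split}
\end{equation}
For the last inequality, note that both terms in the parenthesis are at most $C\kappa^{1/4}$ when $x_2\le\ell$, and at most $Cx_2/\ell$ otherwise. With $\lambda:=-\ell'/\ell\ge0$, the bound $|u_2|\le CBx_2$ also gives
\begin{equation}\label{2.10}
\frac{w_1'}{w_1},\ \frac{h'}{h}\in\Big[\frac\lambda4-CB,\ \lambda+CB\Big].
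\end{equation}
So the derivatives of $f_1/w_1$ and $f_2/w_2$ are bounded by the locally integrable function $C(B+\lambda)N$, uniformly over the trajectories. Hence $N$ is continuous.

As long as $N\le2K$, we have $B\le3\lambda/C_0$ by \eqref{2.7}. If $C_0$ is large, then \eqref{2.9} and \eqref{2.10} yield $|f_1'|\le Kw_1'$ and $|f_2'|\le Kh'=Kw_2'$ during this time, so in fact $N\le K$. By continuity, $N\le K$ on $[0,T)$. The claim follows from \eqref{2.8} and $\kappa\ge\min\{x_2,1\}$.
\end{proof}

We can now prove Theorem \ref{T1}. We may assume that $K:=\|\om_0\|_X>0$.

\bigskip\noindent
{\bf Existence.} For $\eps>0$, the function $\om_0^\eps(x):=\om_0(x_1,x_2+\eps)$ is bounded and Lipschitz on $H$, with $\|\om_0^\eps\|_X\le K$. Let $\om^\eps$ be the global solution from \cite{Yud1} with this (oddly extended) datum. Its flow maps and their inverses are H\"older continuous, so $\om^\eps(t)$ is H\"older continuous on $\overline H$, locally uniformly in $t$. Schauder estimates for the Dirichlet problem then bound $\nabla u^\eps$ on $H$. So the flow maps are bi-Lipschitz on $H$, and $\om^\eps$ is a regular solution on $[0,\infty)$.

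By \eqref{2.1} and conservation of $L^p$ norms, $\|u^\eps(t)\|_{L^\infty}\le CK$ for all $t$. Hence $\ell(t):=1-C_1Kt$ satisfies \eqref{2.7} for a large universal $C_1$. Lemma \ref{L22} gives $\|\om^\eps(t)\|_X\le12K$ for $t\le T:=(2C_1K)^{-1}$. The supports are uniformly bounded, and \eqref{1.1} bounds $\partial_t\om^\eps$ locally on $[0,T]\times H$. So along a sequence $\eps\to0$, the $\om^\eps$ converge locally uniformly on $[0,T]\times H$, and by \eqref{2.1} also in $C([0,T];L^p)$ for each $p<\infty$. The velocities then converge uniformly, and the limit is a regular solution with datum $\om_0$.

\bigskip\noindent
{\bf Uniqueness.} We use the energy argument of \cite{Yud1}. A regular solution is transported by an area-preserving flow on each half-plane, so it solves \eqref{1.1} in distributions on $\R^2$. It also has mean zero and bounded support. Hence $u\in L^\infty_{\rm loc}([0,T);H^1\cap L^\infty)$ and $\partial_tu=-\mathbb P(u\cdot\nabla u)\in L^\infty_{\rm loc}([0,T);L^2)$, with $\mathbb P$ the Leray projection. In particular, $u$ is an admissible weak solution that conserves energy.

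Let $v$ be an admissible weak solution with $v(0)=u(0)$, and let $w:=v-u$ and $E:=\|w\|_{L^2}^2$. Since $v\otimes v$ and $\nabla u$ are in $L^2$, mollification shows that $u$ can be used as a test function in the equation for $v$. This gives
\[
\int u(t)\cdot v(t)\,dx=\|u(0)\|_{L^2}^2+\int_0^t\!\!\int v\cdot(w\cdot\nabla u)\,dxds=\|u(0)\|_{L^2}^2+\int_0^t\!\!\int w\cdot(w\cdot\nabla u)\,dxds ,
\]
and therefore $E(t)\le2\int_0^t\int|\nabla u||w|^2$. For $p\ge2$ we have
\[
\int|\om||w|^2\le\|\om\|_{L^p}\|w\|_{L^4}^{4/p}E^{1-2/p}.
\]
So by \eqref{2.1} and \eqref{2.6}, on any compact time interval where both solutions exist we have $E(t)\le Lp\int_0^tE^{1-2/p}$, with $L$ independent of $p$. It follows that $E(t)\le(2Lt)^{p/2}$, and letting $p\to\infty$ gives $E=0$ on $[0,\frac1{2L})$. Repeating this step shows that $E\equiv0$.

The maximal time $T_{\om_0}$ is thus well defined, and Theorem \ref{T1}(i) is proved.

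\bigskip\noindent
{\bf The blow-up criterion.} Let $T_{\om_0}<\infty$. Applying part (i) with datum $\om(t)$ gives $T_{\om_0}-t\ge c\|\om(t)\|_X^{-1}$. If \eqref{1.4} fails for some $\mu$, define $\ell$ by
\[
\int_{\ell(t)}^1\frac{dr}{\mu(r)}=C_0\int_0^t\big(K+[u(s)]_\mu\big)\,ds .
\]
Then \eqref{2.7} holds because $\mu(r)\ge r$, and $\inf_{t<T_{\om_0}}\ell(t)>0$ because $\mu$ is Osgood. Lemma~\ref{L22} now bounds $\|\om(t)\|_X$ on $[0,T_{\om_0})$, a contradiction. This proves Theorem \ref{T1}(ii).

\bigskip\noindent
{\bf Proof of Theorem \ref{T2}(i).} For $p\ge4$, the Morrey and Calder\'on--Zygmund inequalities give
\[
\osc(u(t),r)\le Cr^{1-2/p}\|\nabla u(t)\|_{L^p}\le Cr^{1-2/p}\,p\,\|\om_0\|_{L^p}.
\]
Choosing $p=p_r:=4+\log\frac1r$, we see that $[u(t)]_\mu$ is bounded uniformly in time for $\mu(r):=r\,p_r\Theta(p_r)$. This is an Osgood modulus by \eqref{1.3}, so $T_{\om_0}=\infty$ by Theorem \ref{T1}(ii). \qed

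\section{Proofs of Theorems \ref{T3} and \ref{T2}(ii)}\label{S3}

Fix $m$ as in \eqref{1.5}. From now on, $C$ and $c$ may depend on $m$ but on nothing else. Since $m'$ is bounded on $\R^+$ and $m(2s)-m(s)\le2\sqrt{\log2s}\le m(s)$ for large $s$, we have
\begin{equation}\label{3.1}
m(s+s')\le C(1+s')\,m(s)\qquad\text{and}\qquad m(2s)\le Cm(s)\qquad\text{for all }s,s'\ge0 .
\end{equation}

We prove both parts of Theorem \ref{T3} together. Let $k\in(\log\frac1\delta,\infty]$ and let $\om$ be the regular solution with datum $\om_{0,k}$. By uniqueness it is odd in $x_1$. Hence $u_1=0$ on the vertical axis, the quadrant $Q:=\R^+\times\R^+$ is invariant, and $\om\ge0$ on $Q$.

We have $|\om_{0,k}(x)|\le\chi_{[-2,2]^2}(x)\,m(\log\frac1{|x_2|})$, and the flow preserves area. So there is $U\ge1$, depending only on $m$, such that $|u|\le U$ at all times. Moreover,
\begin{equation}\label{3.2}
\int_{B_r(z)}|\om(t,y)|\,dy\le Cr^2\,m\Big(\log\frac1r\Big)\qquad\text{for all }z\in\R^2\text{ and }r>0 .
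\end{equation}
Indeed, for $r\le1$ the integral is at most $8\int_0^{r^2}m(\log\frac1s)\,ds$ and we use \eqref{3.1}, while for $r\ge1$ it is at most $C$.

For $x\in Q$ we will use the coordinates
\[
\xi:=\log\frac1{x_1}\qquad\text{and}\qquad\eta:=\log\frac1{x_2},
\]
so $x_2\le x_1$ means that $\xi\le\eta$. As in \cite{KS}, the main part of the velocity is a hyperbolic flow of strength
\[
\Omega(x_1):=\frac4\pi\int_{Q\setminus B_{4x_1}(0)}\frac{y_1y_2}{|y|^4}\,\om(y)\,dy .
\]
The next lemma refines the key lemma of \cite{KS}. Its point is that near $\partial H$, the error in $u_2$ is governed by the distance of $\om$ from functions of $x_2$ rather than by the size of $\om$. It concerns a fixed time, and its proof is postponed to the end of the section.

\begin{lemma}\label{L31}
Let $\om\in X$ be odd in $x_1$ and satisfy \eqref{3.2}, and let $0<x_2\le x_1\le\frac1{10}$.

(i) We have $|u_1(x)/x_1+\Omega(x_1)|\le Cm(\xi)$. If $x_2=x_1$, then also $|u_2(x)/x_2-\Omega(x_1)|\le Cm(\xi)$.

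(ii) Let $d\in(0,\frac14]$, $\theta\in[0,\frac12]$, and $S:=(x_1-dx_1,x_1+dx_1)\times(0,dx_1)$. Assume that for some function $\beta$ and all $y\in S$ we have, with $\sigma:=\log\frac1{y_2}$,
\[
|\om(y)-\beta(y_2)|\le20\sqrt{\log\sigma}\,(\xi/\sigma)^\theta .
\]
Then
\[
\Big|\frac{u_2(x)}{x_2}-\Omega(x_1)\Big|\le Cd^{-1/2}m(\xi)+C\sqrt{\log\eta}\;\eta^{1-\theta}\xi^\theta .
\]
\end{lemma}

\bigskip\noindent
{\bf The trapezoid.} Let $c_1>0$ be the constant in \eqref{3.5} below, which depends only on $m$. Let $\rho\in(0,\frac1{10}]$ be small, again depending only on $m$. Let $Z$ solve
\[
Z'=c_1Z\,m(Z),\qquad Z(0)=\log\frac1\delta .
\]
By \eqref{1.5}, $Z$ diverges at the finite time $T_*:=\int_{Z(0)}^\infty\frac{ds}{c_1s\,m(s)}$, and $T_*\to0$ as $\delta\to0$. We take $\delta$ so small that
\begin{equation}\label{3.3}
\delta<\frac\rho4\qquad\text{and}\qquad T_*\le\min\Big\{T_0,\frac\rho{4U}\Big\}.
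\end{equation}
For $t\in[0,T_*)$ define
\[
a(t):=e^{-Z(t)}\in(0,\delta],\qquad b(t):=\rho-2Ut\in\Big[\frac\rho2,\rho\Big],\qquad\theta(t):=\frac12-t\in\Big[\frac14,\frac12\Big],
\]
and
\[
R_t:=\{x\in Q\,|\,a(t)<x_1<b(t)\text{ and }x_2<x_1\}.
\]
On $R_t$ we have $\eta>\xi>\log\frac1\rho$, so both coordinates are as large as we need when $\rho$ is small.

Let $I$ be the interval of all $t\in[0,T_*)$ such that $t<T_{\om_{0,k}}$ and $Z(t)<k$. We will show that for all $t\in I$,
\begin{equation}\label{3.4}
|\om(t,x)-m_k(\eta)|\le10\sqrt{\log\eta}\,\Big(\frac\xi\eta\Big)^{\theta(t)}\qquad\text{for all }x\in R_t .
\end{equation}
The left-hand side vanishes at $t=0$. In the next three steps we assume that \eqref{3.4} holds on $[0,t_1]$ for some $t_1\in I$.

\bigskip\noindent
{\bf The strain and the flow across $\partial R_t$.} Let $t\le t_1$ and $x_1\in[a(t),b(t)]$. Consider any $y$ with $\frac{y_1}2<y_2<y_1$ and $s:=\log\frac1{y_1}\in[\frac\xi2,\xi-2]$. Then $4x_1<y_1\le\frac12$ and $\log\frac1{y_2}<\xi\le Z(t)<k$.

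If $y_1<\frac\rho2$, then $y\in R_t$, so \eqref{3.4} and the second condition in \eqref{1.5} give $\om(t,y)\ge\frac12m(s)$. If instead $y_1>\rho$, we use that particles have moved by at most $Ut\le\frac\rho4$. So $\Phi_t^{-1}(y)\in[\delta,1]\times(0,2y_1]$, and $\om(t,y)\ge m(s-1)$.

In both cases $\om(t,y)\ge c\,m(\xi)$ by \eqref{3.1}. The two cases only omit an interval of $s$ of length $\log2$, and $\int_{y_1/2}^{y_1}y_1y_2|y|^{-4}dy_2=\frac3{20y_1}$. Since $\om\ge0$ on $Q$, we obtain
\begin{equation}\label{3.5}
\Omega(t,x_1)\ge c\Big(\frac\xi2-3\Big)m(\xi)\ge4c_1\,\xi\,m(\xi),
\end{equation}
with $c_1>0$ depending only on $m$. For small $\rho$, Lemma \ref{L31}(i) and continuity of $u$ now yield
\begin{equation}\label{3.6}
-\frac{u_1(t,x)}{x_1}\ge3c_1\,\xi\,m(\xi)\qquad\text{on }\overline{R_t},
\end{equation}
as well as $u_2>0$ on the diagonal side of $R_t$. Recalling that $a'=-c_1aZm(Z)$ and $b'=-2U$, we see that on the closed left, right, and diagonal sides of $R_t$ we have, respectively,
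\begin{equation}\label{3.7}
u_1<a'(t),\qquad u_1>b'(t),\qquad u_2>u_1 .
\end{equation}
So fluid crosses these three sides only outward, and it cannot cross $\partial H$. Consequently, if \eqref{3.7} holds on some $[0,t']$, then a trajectory that is in $R_{t'}$ at time $t'$ is in $R_t$ at each time $t\le t'$.

\bigskip\noindent
{\bf Near conservation of $\log(x_1x_2)$.} Fix a trajectory $x(t)$ with $x(t_1)\in R_{t_1}$, so that $x(t)\in R_t$ for all $t\le t_1$. Let $\xi(t),\eta(t)$ be its coordinates, and let $n:=\xi+\eta$ and $n_0:=n(0)$. By \eqref{3.6},
\begin{equation}\label{3.8}
\xi'\ge3c_1\,\xi\,m(\xi).
\end{equation}
We apply Lemma \ref{L31}(ii) at $x(t)$, with $\theta=\theta(t)$, $\beta(y_2)=m_k(\log\frac1{y_2})$, and
\[
d:=\min\Big\{\frac14,\ \frac{x_1-a}{x_1},\ \frac{b-x_1}{x_1}\Big\}.
\]
Then $S\subseteq R_t$ and $\log\frac1{y_1}\le2\xi$ on $S$, so the hypothesis follows from \eqref{3.4}. The strain $\Omega$ cancels in $n'=-u_1/x_1-u_2/x_2$, and we find that
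\begin{equation}\label{3.9}
|n'|\le Cd^{-1/2}m(\xi)+C\sqrt{\log\eta}\;\eta^{1-\theta}\xi^\theta .
\end{equation}

To integrate the first term, let $D:=Z-\xi>0$. Since $(x_1-a)/x_1=1-e^{-D}$ and $x_1^{1/2}m(\xi)\le C$, we have
\[
d^{-1/2}m(\xi)\le Cm(\xi)+C\chi_{\{D\le1\}}\,m(\xi)D^{-1/2}+C(b-x_1)^{-1/2}.
\]
By \eqref{3.8}, the integral of $m(\xi)$ over $[0,t]$ is at most $C\log\xi(t)$. When $D\le1$, we have $Zm(Z)\le2\xi m(\xi)$ and hence $D'\le-c_1\xi m(\xi)\le-m(\xi)$. So $D$ keeps decreasing once it is at most 1, and the middle term integrates to at most $C\int_0^1s^{-1/2}ds$. The same bound holds for the last term because $(b-x_1)'\le-U\le-1$. Therefore
\begin{equation}\label{3.10}
\int_0^td^{-1/2}m(\xi)\,dt'\le C\log\xi(t).
\end{equation}

For the second term in \eqref{3.9}, let
\[
F(t):=n_0^{1-\theta(t)}\,\xi(t)^{\theta(t)} .
\]
As long as $|n-n_0|\le\frac{n_0}2$, the inequality $\xi\le\eta$ gives $\xi\le F\le n_0$ and $\eta\in[\frac{n_0}4,2n_0]$. From $\theta'=-1$, \eqref{3.8}, and $m(\xi)\ge\log\xi$ we then obtain
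\begin{equation}\label{3.11}
\frac{F'}F=\log\frac{n_0}\xi+\theta\,\frac{\xi'}\xi\ge\log\frac{n_0}\xi+\frac{3c_1}4\log\xi\ge c\log n_0 .
\end{equation}
This is why $\theta$ decreases in time: it produces the term $\log(n_0/\xi)$, which handles the trajectories that are extremely close to $\partial H$.

The second term in \eqref{3.9} is thus at most $C\sqrt{\log n_0}\,F\le C(\log n_0)^{-1/2}F'$. Together with \eqref{3.10} and $\xi\le F$, this shows for small $\rho$ that
\begin{equation}\label{3.12}
|n(t)-n_0|\le C\log\xi(t)+\frac{CF(t)}{\sqrt{\log n_0}}\le\frac{F(t)}8\le\frac{n_0}8 .
\end{equation}
Hence $|n-n_0|$ never reaches $\frac{n_0}2$, and \eqref{3.12} holds on all of $[0,t_1]$.

\bigskip\noindent
{\bf Closing the bootstrap.} At time $t_1$, let $G:=\eta^{1-\theta}\xi^\theta\in[\xi,\eta]$. We have $F\le4G$ and $0\le\xi-\xi(0)\le G$, so \eqref{3.12} gives
\[
\eta(0)-\eta=(\xi-\xi(0))+(n_0-n)\in\Big[-\frac G2,\frac{3G}2\Big].
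\]
In particular, $\eta(0)\in[\frac\eta2,\frac{5\eta}2]$. Since $x(0)\in R_0$, we have $\om(t_1,x(t_1))=m_k(\eta(0))$. The last condition in \eqref{1.5} now yields
\begin{equation}\label{3.13}
|\om(t_1,x(t_1))-m_k(\eta)|\le\frac{3G}2\cdot\frac{2\sqrt{\log(5\eta/2)}}{\eta/2}\le7\sqrt{\log\eta}\,\Big(\frac\xi\eta\Big)^{\theta(t_1)}.
\end{equation}
That is, \eqref{3.4} holds at time $t_1$ with 7 in place of 10. This is the last place where we decrease $\rho$.

We next extend \eqref{3.4} past $t_1$. The inequalities \eqref{3.7} are strict, the sides of $R_t$ are compact, and $u$ is continuous. So \eqref{3.7} holds on $[0,t_1+\eps]\subseteq I$ for all small $\eps>0$. Any trajectory that is in $R_t$ at a time $t\in(t_1,t_1+\eps]$ is then in $R_{t_1}$ at time $t_1$, and satisfies \eqref{3.13}.

By \eqref{2.6}, there is $L$ independent of $\eps$ such that $|u_j|\le Lx_j$ on $[0,t_1+\eps]\times Q$ for $j=1,2$. So $\xi$ and $\eta$ change by at most $L\eps$ between the times $t_1$ and $t$, uniformly over all such trajectories. During this time $\om$ does not change, and $m_k(\eta)$ changes by at most
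\[
CL\eps\,\frac{\sqrt{\log\eta}}{\eta}\le CL\eps\sqrt{\log\eta}\,\Big(\frac\xi\eta\Big)^{\theta}.
\]
Also, since $\theta$ decreases and $\xi<\eta$, the value of $\sqrt{\log\eta}\,(\xi/\eta)^\theta$ at time $t_1$ is at most $1+CL\eps$ times its value at time $t$. Hence \eqref{3.4} holds on $[0,t_1+\eps]$ when $\eps$ is small.

The set of $t_1\in I$ such that \eqref{3.4} holds on $[0,t_1]$ is thus open in $I$. It contains $0$, and it is closed in $I$ by continuity of $\om$, $a$, and $b$. So \eqref{3.4}, and therefore also \eqref{3.7}, holds on all of $I$.

\bigskip\noindent
{\bf Proof of Theorem \ref{T3}.} (i) Let $k=\infty$ and suppose that $T_{\om_{0,\infty}}>T_*$. Then $I=[0,T_*)$ and $L:=\sup_{t\le T_*}\|\om(t)\|_X<\infty$. Since $\om$ vanishes on the vertical axis, the bound on $\partial_1\om$ gives
\[
\om(t,2a(t),a(t))\le2L\,a(t)^{1/2}\to0\qquad\text{as }t\to T_* .
\]
But $(2a(t),a(t))\in R_t$, so by \eqref{3.4} this value is at least $m(Z(t))-10\sqrt{\log Z(t)}$, which diverges. This contradiction proves that $T_{\om_{0,\infty}}\le T_*\le T_0$.

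(ii) If $k<\infty$, the solution is global by Theorem \ref{T2}(i) with $\Theta\equiv1$. So $I=[0,t_k)$, where $Z(t_k)=k$ and $t_k<T_0$. The particle starting at $(\delta,0)=(a(0),0)$ stays on $\R^+\times\{0\}$. By the first inequality in \eqref{3.7}, its first coordinate is at most $a(t)$ for $t\in I$, and hence at most $e^{-k}$ at time $t_k$. It never moves to the right, because for $x=(x_1,0)$ with $x_1>0$ and $\tilde y:=(-y_1,y_2)$ we have
\[
u_1(t,x)=-\frac1\pi\int_Qy_2\Big(\frac1{|x-y|^2}-\frac1{|x-\tilde y|^2}\Big)\om(t,y)\,dy\le0 .
\]
The flow on $\partial H$ is odd and preserves order, so the claim follows. \qed

\bigskip\noindent
{\bf Proof of Theorem \ref{T2}(ii).} Let $A(z):=\Theta(e^z)$ for $z\ge0$. Then $\int_0^\infty\frac{dz}{A(z)}<\infty$, and monotonicity of $A$ forces $A(z)/z\to\infty$. Define $M_0(z):=A(0)$ for $z<0$, and
\[
M_0(z):=\min_{w\in[0,z]}\big(A(w)+z^{3/2}-w^{3/2}\big)\qquad\text{for }z\ge0 .
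\]
For $0\le z\le z'$ we have $0\le M_0(z')-M_0(z)\le(z')^{3/2}-z^{3/2}$. Considering $w\ge\frac z2$ and $w\le\frac z2$ separately, we also get
\[
\min\{A(z/2),\,z^{3/2}/2\}\le M_0(z)\le A(z).
\]
Let $M$ be the convolution of $M_0$ with a smooth probability density supported in $[0,1]$. Then $M_0(z-1)\le M(z)\le M_0(z)$ and $0\le M'(z)\le\frac32\sqrt z$ for $z\ge0$, while $M=A(0)$ on $(-\infty,0]$.

Set $m(s):=M(\log s)$ for $s\ge1$ and $m(s):=A(0)$ for $s\le1$. This $m$ is smooth and non-decreasing, satisfies \eqref{1.5}, and has $m\le\Theta$ on $[1,\infty)$. By Theorem \ref{T3}(i), the datum $\om_0:=\om_{0,\infty}\in X\cap C^\infty(H)$ has $T_{\om_0}<\infty$ when $\delta$ is small.

It remains to check that $\om_0\in Y_\Theta$. For $p\ge1$ and $s\ge0$, the doubling bound in \eqref{3.1} gives $m(s)\le Cm(p)(1+s/p)^C\le Cm(p)e^{s/(2p)}$. Hence
\[
\|\om_0\|_{L^p}^p\le C\int_{-1}^\infty m(s)^pe^{-s}\,ds\le\big(Cm(p)\big)^p\le\big(C\Theta(p)\big)^p ,
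\]
and the proof is complete. \qed

\bigskip\noindent
{\bf The velocity estimate.} We are left with proving Lemma \ref{L31}.

\begin{proof}[Proof of Lemma \ref{L31}]
Let $r:=x_1$. Write $u=u^{\rm far}+u^{\rm near}$, where the two fields are generated by the restrictions of $\om$ to $\R^2\setminus B_{4r}(0)$ and to $B_{4r}(0)$.

We have $u^{\rm far}=(-\partial_2\psi,\partial_1\psi)$, where $\psi$ is odd in both variables and harmonic on $B_{4r}(0)$, with
\[
\partial_1\partial_2\psi(z)=\frac1\pi\int_{|y|>4r}\frac{(z_1-y_1)(z_2-y_2)}{|z-y|^4}\,\om(y)\,dy .
\]
Thus $\partial_1\partial_2\psi(0)=\Omega(r)$. For $|z|\le2r$, summing \eqref{3.2} over dyadic annuli gives
\[
|\partial_1\partial_2\psi(z)-\Omega(r)|\le Cr\int_{|y|>4r}\frac{|\om(y)|}{|y|^3}\,dy\le Cm(\xi).
\]
Since $\partial_2\psi=0$ on the vertical axis and $\partial_1\psi=0$ on the horizontal one, both $-u_1^{\rm far}(x)/x_1$ and $u_2^{\rm far}(x)/x_2$ are averages of $\partial_1\partial_2\psi$ over segments in $B_{2r}(0)$. So both are within $Cm(\xi)$ of $\Omega(r)$.

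Another dyadic summation, using \eqref{3.1} and \eqref{3.2}, shows that
\begin{equation}\label{3.14}
\int_{B_h(x)}\frac{|\om(y)|}{|x-y|}\,dy\le Ch\,m\Big(\log\frac1h\Big)\qquad\text{for }h\in(0,1].
\end{equation}
Taking $h=6r$ gives $|u^{\rm near}(x)|\le Cr\,m(\xi)$. This proves both claims in (i).

For (ii), let $\bar y:=(y_1,-y_2)$. Oddness in $x_2$ gives
\[
\frac{u_2^{\rm near}(x)}{x_2}=\frac2\pi\int_{H\cap B_{4r}(0)}J(y)\,\om(y)\,dy,
\]
where
\[
J(y):=\frac{y_1-x_1}{4x_2}\Big(\frac1{|x-y|^2}-\frac1{|x-\bar y|^2}\Big)=\frac{(y_1-x_1)\,y_2}{|x-y|^2\,|x-\bar y|^2}.
\]
On $H$ we have $|J(y)|\le|x-y|^{-1}|x-\bar y|^{-1}$ and $|x-\bar y|\ge\max\{|x-y|,x_2\}$. Let $h:=\frac12d\,r$. The set $B_{6r}(x)\setminus B_h(x)$ is covered by $C\log\frac1d$ dyadic annuli, so \eqref{3.1} and \eqref{3.2} yield
\begin{equation}\label{3.15}
\int_{(H\cap B_{4r}(0))\setminus B_h(x)}|J\om|\le C\Big(\log\frac1d\Big)\,m\Big(\xi+\log\frac2d\Big)\le Cd^{-1/2}m(\xi).
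\end{equation}
If $x_2\ge h$, then \eqref{3.14} bounds the integral of $|J\om|$ over $B_h(x)$ by $Cm(\log\frac1h)\le Cd^{-1/2}m(\xi)$, and we are done.

If $x_2<h$, then $H\cap B_h(x)\subseteq S\subseteq B_{4r}(0)$. By \eqref{3.15}, we only need to estimate the integral over $S$. For each $y_2\ne x_2$, the function $J$ is odd in $y_1-x_1$, so we may subtract $\beta(y_2)$ from $\om$ when integrating in $y_1$. The first formula for $J$ gives
\[
\int_\R|J(y)|\,dy_1=\frac1{2x_2}\log\Big|\frac{x_2+y_2}{x_2-y_2}\Big| .
\]
Substituting $y_2=e^{-\sigma}$, we therefore obtain
\[
\Big|\int_SJ\om\Big|\le10\int_\xi^\infty\sqrt{\log\sigma}\,\Big(\frac\xi\sigma\Big)^\theta W(\sigma-\eta)\,d\sigma,\qquad W(s):=e^{-s}\log\Big|\frac{1+e^{-s}}{1-e^{-s}}\Big| .
\]
The function $W$ is bounded on $(-\infty,-1]$, integrable on $[-1,1]$, and at most $Ce^{-2s}$ on $[1,\infty)$. Since $\theta\le\frac12$, the part of the integral with $\sigma\le\eta-1$ is at most $C\sqrt{\log\eta}\,\eta^{1-\theta}\xi^\theta$. For the remaining $\sigma$ we have
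\[
\sqrt{\log\sigma}\,\sigma^{-\theta}\le C(1+|\sigma-\eta|)\sqrt{\log\eta}\,\eta^{-\theta},
\]
so they contribute at most $C\sqrt{\log\eta}\,\eta^{-\theta}\xi^\theta$. This proves (ii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BK} F. Bernicot and S. Keraani, {\it On the global well-posedness of the 2D Euler equations for a large class of Yudovich type data}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 47} (2014), 559--576.

\bibitem{DEL} T.D. Drivas, T.M. Elgindi, and J. La, {\it Propagation of singularities by Osgood vector fields and for 2D inviscid incompressible fluids}, arXiv:2203.15554.

\bibitem{EMS} T.M. Elgindi, R.W. Murray, and A.R. Said, {\it Wellposedness and singularity formation beyond the Yudovich class}, arXiv:2312.17610.

\bibitem{Hol} E. H\"older, {\it \"Uber die unbeschr\"ankte Fortsetzbarkeit einer stetigen ebenen Bewegung in einer unbegrenzten inkompressiblen Fl\"ussigkeit}, Math. Z. {\bf 37} (1933), 727--738.

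\bibitem{HQSZ1} T.Y. Hou, X. Qin, P. Song, and W. Zhang, {\it Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity}, arXiv:2610.40553.

\bibitem{HQSZ2} T.Y. Hou, X. Qin, P. Song, and W. Zhang, {\it A sharp uniqueness-nonuniqueness dichotomy for neutral vortex arrays in 2D Euler equations}, arXiv:2610.40552.

\bibitem{JKY} I.-J. Jeong, J. Kim, and Y. Yao, {\it On well-posedness of $\alpha$-SQG equations in the half-plane}, Trans. Amer. Math. Soc. {\bf 378} (2025).

\bibitem{KRYZ} A. Kiselev, L. Ryzhik, Y. Yao, and A. Zlato\v s, {\it Finite time singularity for the modified SQG patch equation}, Ann. of Math. (2) {\bf 184} (2016), 909--948.

\bibitem{KS} A. Kiselev and V. \v Sver\'ak, {\it Small scale creation for solutions of the incompressible two-dimensional Euler equation}, Ann. of Math. (2) {\bf 180} (2014), 1205--1220.

\bibitem{KZ} A. Kiselev and A. Zlato\v s, {\it Blow up for the 2D Euler equation on some bounded domains}, J. Differential Equations {\bf 259} (2015), 3490--3494.

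\bibitem{MTXX} Q. Miao, C. Tan, L. Xue, and Z. Xue, {\it Local regularity and finite-time singularity for a class of generalized SQG patches on the half-plane}, arXiv:2410.19273.

\bibitem{Ser} P. Serfati, {\it Pertes de r\'egularit\'e pour le laplacien et l'\'equation d'Euler sur $\R^n$}, preprint, 1994.

\bibitem{Shi} K.R. Shikh Khalil, {\it BMO vorticity strong ill-posedness for the 2d incompressible Euler equation}, arXiv:2611.11950.

\bibitem{Vis1} M. Vishik, {\it Incompressible flows of an ideal fluid with vorticity in borderline spaces of Besov type}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 32} (1999), 769--812.

\bibitem{Vis2} M. Vishik, {\it Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Parts I and II}, arXiv:1805.09426 and arXiv:1805.09440.

\bibitem{Wol} W. Wolibner, {\it Un th\'eor\`eme sur l'existence du mouvement plan d'un fluide parfait, homog\`ene, incompressible, pendant un temps infiniment long}, Math. Z. {\bf 37} (1933), 698--726.

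\bibitem{Yud1} V.I. Yudovich, {\it Non-stationary flows of an ideal incompressible fluid}, Zh. Vych. Mat. {\bf 3} (1963), 1032--1066.

\bibitem{Yud2} V.I. Yudovich, {\it Uniqueness theorem for the basic nonstationary problem in the dynamics of an ideal incompressible fluid}, Math. Res. Lett. {\bf 2} (1995), 27--38.

\bibitem{Zla} A. Zlato\v s, {\it Local regularity and finite time singularity for the generalized SQG equation on the half-plane}, arXiv preprint, 2023.

\end{thebibliography}
\end{document}
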